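# The absolute Galois groups of all dyadic local fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit generators and relations for the absolute Galois group of every finite extension of $\mathbb Q_2$. Together with the theorem of Jannsen and Wingberg for odd $p$, this covers all $p$-adic fields. We deduce the Jarden–Ritter isomorphism criterion for all dyadic fields. We also prove a lifting criterion for automorphisms, and show that every finite group of odd order embeds in the outer automorphism group of each of these Galois groups.

## 1. Introduction

### 1.1. Known results

Let $K/\mathbb Q_p$ be finite, with absolute Galois group $G_K$. The maximal pro-$p$ quotient of $G_K$ is known by work of Shafarevich, Demushkin, Serre and Labute [La]. A presentation of $G_K$ itself was known in three cases:

- $p$ is odd (Jannsen–Wingberg [JW], 1982);
- $p=2$ and $K(\sqrt{-1})/K$ is unramified (Diekert [Di], 1984);
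- $K=\mathbb Q_2$ (an AI-assisted solution written up by Roe and Turturean [RT], 2026).

To my knowledge the other dyadic fields have remained open. They include $\mathbb Q_2(\sqrt{\pm2})$ and every proper extension of $\mathbb Q_2$ with odd ramification index. We treat all dyadic fields at once, without using the earlier presentations.

### 1.2. The presentation

From now on $K/\mathbb Q_2$ has degree $d=ef$ and residue field of order $q=2^f$. Let $\chi:G_K\to\mathbb Z_2^\times$ be the cyclotomic character, and let $U$ be the image of inertia under $\chi$. Let $c$ be an odd integer such that $\chi$ maps Frobenius lifts into $cU$. By class field theory, for a uniformizer $\varpi$,

$$U=N_{K/\mathbb Q_2}(\mathcal O_K^\times),\qquad cU=2^fN_{K/\mathbb Q_2}(\varpi)^{-1}U.$$

Let $K^0$ be the maximal abelian subextension of $K/\mathbb Q_2$, and put
$$m=[K:K^0]=e/[\mathbb Z_2^\times:U].$$
Exactly one of the following cases holds.

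- **I.** $-1\notin U$. Then $d$ is even and $U$ is procyclic. Choose an integer $a$ that generates $U$, and put $t=0$.
- **II.** $-1\in U$ and $m$ is even. Then $d$ is even, and $d\ge4$ because quadratic extensions are abelian.
- **III.** $-1\in U$, $m$ is odd and $d$ is even.
- **IV.** $d$ is odd. Then $U=\mathbb Z_2^\times$ and $m$ is odd.

In cases II–IV, write $U=\{\pm1\}\times(1+2^k\mathbb Z_2)$ with $k\ge2$, and choose $c\equiv1\pmod4$. In case II, put $a=1+2^k$ and $t=0$. In cases III and IV, take $c=1+2^k$ if $cU=U$, and put
$$t=2^{\,k-v_2(c-1)},\qquad a=c^t,\qquad h=t(c-1)/2.$$
Thus $a$ generates $1+2^k\mathbb Z_2$, and $h$ is even. In case IV we have $c=a=5$, $t=1$ and $h=2$.

Write $g^\omega$ for the $2$-primary part of an element $g$ of a profinite group. Put
$$\{g,x\}_n=gxg^{-1}x^{-n},\qquad [g,x]=\{g,x\}_1.$$
In the letters $\sigma,\tau,x_0,\dots,x_d$, define
$$S=\sigma^\omega,\qquad u_i=(x_i\tau)^\omega,\qquad v_i=u_i^{-1}x_i,\qquad y=u_0S^{-t}.$$
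Define a word $A$ as follows. The trailing products of commutators may be empty.

$$
\begin{array}{lll}
\text{I:}&A=\{\sigma,y\}_c\,\{u_1,u_2\}_a\,[u_3,u_4]\cdots[u_{d-1},u_d],\\[2pt]
\text{II:}&A=\{\sigma,y\}_c\,\{u_1,u_2\}_a\,\{u_3,u_4\}_{-1}\,[u_5,u_6]\cdots[u_{d-1},u_d],\\[2pt]
\text{III:}&A=\{\sigma,y\}_c\,\{u_1,z\}_{-1}\,[u_3,u_4]\cdots[u_{d-1},u_d],&z=u_2S^{-h},\\[2pt]
\text{IV:}&A=\{\sigma,y\}_c\;z^2\,[u_2,u_3]\cdots[u_{d-1},u_d],&z=u_1S^{-h}.
\end{array}
$$

Finally, put
$$
B=\begin{cases}
v_0\,[v_1,v_2]\cdots[v_{d-1},v_d]&(d\text{ even}),\\
v_0\,v_1^2\,[v_1,Sv_1S^{-1}]\,[v_2,v_3]\cdots[v_{d-1},v_d]&(d\text{ odd}).
\end{cases}
$$

**Theorem A.** *For every finite extension $K/\mathbb Q_2$, the group $G_K$ is isomorphic to the profinite group with generators $\sigma,\tau,x_0,\dots,x_d$, subject to the following conditions:*

1. *the closed normal subgroup generated by $x_0,\dots,x_d$ is pro-$2$;*
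2. *$\sigma\tau\sigma^{-1}=\tau^q$;*
3. *$AB=1$.*

*The subgroup in the first condition corresponds to wild inertia.*

### 1.3. Further results

**Theorem B.** *Let $K$ and $L$ be finite extensions of $\mathbb Q_2$. Then $G_K\cong G_L$ if and only if $[K:\mathbb Q_2]=[L:\mathbb Q_2]$ and $K^0=L^0$.*

Jarden and Ritter [JR] proved this criterion for $p$-adic fields under a hypothesis on roots of unity, which for $p=2$ is $\sqrt{-1}\in K$. It was extended by Ritter [Ri] and Jenkner [Je]. As far as I know, sufficiency had been proved only where the structure theorems of §1.1 apply.

Let $K^{\rm tame}$ be the maximal tamely ramified extension of $K$.

**Theorem C.** *Let $\Omega/K$ be a Galois extension containing $K^{\rm tame}(\mu_{2^\infty})$, with group $\Gamma$. An automorphism of $\Gamma$ lifts to an automorphism of $G_K$ if and only if it preserves $\chi$ and multiplies the map*
$$H^2(\Gamma,\mu_{2^\infty})\longrightarrow H^2(G_K,\mu_{2^\infty})=\mathbb Q_2/\mathbb Z_2$$
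*by an element of $\mathbb Z_2^\times$.*

**Theorem D.** *For every finite extension $K/\mathbb Q_2$, every finite group of odd order is isomorphic to a subgroup of $\operatorname{Aut}(G_K)$ that injects into $\operatorname{Out}(G_K)$.*

### 1.4. Method and credit

The starting point for Theorem D is Nishio's construction of automorphisms of $G_K$ for odd $p$ [Ni]. He checks the defining relation only in a quotient where wild inertia has class two, and then lifts by Wingberg's theorem [Wi]. The ambiguity of the lift is controlled by groups of $1$-cocycles. It is pro-$p$, so it can be split off from everything of order prime to $p$.

Theorems A and B concern isomorphisms between two different groups. Theorem 3.1 is the lifting principle needed at $p=2$, and we prove it by summing over the torsors of $1$-cocycles. Apart from a check involving $\chi$, it reduces Theorem A to evaluating $AB$ in groups whose wild part has class two. There the coprime decomposition of $x_i\tau$ separates $A$ from $B$.

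Several other ideas are borrowed.

- Words of the form $(x\tau)^\omega$ occur in [JW], [Di] and [RT].
- From [RT], as I recall it, come the strategy of counting surjections with quadratic Gauss sums, the form in Lemma 2.3, and the use of deep units to find the sign on the Galois side.
- The weighted counts in §3 are relative Dijkgraaf–Witten invariants; compare [BG] for pro-$p$ groups. Their reduction is modelled on Clifford theory.
- The use of crossed homomorphisms in §5.1 follows Labute [La].

We use local class field theory, Tate duality, the local Euler characteristic formula, the structure of the tame quotient, and the finite generation of $G_K$; see [NSW, Ch. VII]. Other inputs are stated where they are used. All homomorphisms and cochains are continuous.

## 2. Tame modules and quadratic forms

Identify $\operatorname{Gal}(K^{\rm tame}/K)$ with the profinite group
$$T=\langle\sigma,\tau\mid\sigma\tau\sigma^{-1}=\tau^q\rangle .$$
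Define $\nu:T\to\mathbb Z_2$ by $\nu(\sigma)=1$ and $\nu(\tau)=0$. Its kernel has order prime to $2$, so $\operatorname{cd}_2T=1$.

A *simple module* means a finite simple $\mathbb F_2[T]$-module. If $E\to T$ is surjective with pro-$2$ kernel, every finite simple $\mathbb F_2[E]$-module is of this kind. Write $M^*=\operatorname{Hom}(M,\mathbb F_2)$.

If $M$ is simple and nontrivial, then $M^{\ker\nu}=0$. Hence
$$H^i(T,M)=0\quad\text{for all }i\ge0. \tag{1}$$

Call $M$ *ramified* if $\tau$ acts nontrivially; then $M^\tau=0$. If $M$ is unramified, then $\sigma$ has irreducible minimal polynomial of degree $\dim M$, and $S$ acts trivially.

**Lemma 2.1.** *Let $M$ be simple and ramified. Let $\Delta$ be the image of $T$ in $GL(M)$, and let $C=\langle S\rangle\subset\Delta$. Then $\tau$ has irreducible minimal polynomial, $C$ acts faithfully on $\langle\tau\rangle\subset\Delta$, and $M$ is free over $\mathbb F_2[C]$. In particular, $M$ is projective over $\mathbb F_2[\Delta]$.*

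*Proof.* The operator $\tau$ is semisimple, and $R(\tau^q)=R(\tau)^q$ for $R\in\mathbb F_2[X]$. So the kernel of each $R(\tau)$ is $T$-stable. This proves the first assertion.

An element of $C$ that centralizes $\tau$ is a central $2$-element of $\Delta$. Its fixed space is a nonzero submodule, so it is trivial.

All eigenvalues of $\tau$ have the same order. Hence $C$ permutes the eigenspaces in $M\otimes\overline{\mathbb F}_2$ freely, and $M$ is free over $\mathbb F_2[C]$. Finally, $C$ is a Sylow $2$-subgroup of $\Delta$. ∎

A quadratic form $Q$ on an $\mathbb F_2$-space $V$ is *nondegenerate* if its polarization is. In that case
$$\sum_{x\in V}(-1)^{Q(x)}=(-1)^{\operatorname{Arf}Q}\,|V|^{1/2}.$$
The Arf invariant is zero if $Q$ vanishes on a subspace of half the dimension.

**Lemma 2.2.** *Suppose that a nondegenerate quadratic space $(V,Q)$ has an isometry $g$ with irreducible minimal polynomial of degree $n>1$. Then $\operatorname{Arf}Q\equiv(\dim V)/n\pmod2$.*

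*Proof.* The adjoint involution of the field $\mathbb F_2[g]$ sends $g$ to $g^{-1}\ne g$. So $n=2n'$, and the $2^{n'}+1$ elements $u$ of norm one preserve the polarization. For such $u$, the function $Q\circ u-Q$ is a $g$-invariant linear form, hence zero.

These elements act freely on $V\setminus\{0\}$. Therefore
$$(-1)^{\operatorname{Arf}Q}\,(2^{n'})^{\dim V/n}\equiv1\pmod{2^{n'}+1},$$
which gives the claim. ∎

**Lemma 2.3.** *Suppose $f$ is odd. Let $M$ be a ramified simple module with a nondegenerate invariant quadratic form $\varphi$, whose polarization is $b$. Then*
$$\Theta(x)=\varphi(x)+b(x,Sx)$$
*is nondegenerate and has Arf invariant zero.*

*Proof.* Choose a basis of $M$ that is permuted freely by $C$. In this basis, lift $\varphi$ to an integral quadratic form with coefficients $0$ and $1$. The lift is $C$-invariant. Let $J$ be the matrix of its polarization.

The corresponding lift of $\Theta$ has polarization matrix $J(1+S+S^{-1})$. Since $|C|$ is a power of $2$, the determinant of $1+S+S^{-1}$ on $\mathbb Z[C]$ is
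$$\pm\prod_{\zeta^{|C|}=1}(1+\zeta+\zeta^2)=\pm3.$$
In particular, $\Theta$ is nondegenerate.

Over $\mathbb Z_2$, a quadratic form with unimodular polarization is an orthogonal sum of planes $XY$ and $X^2+XY+Y^2$. These have determinants $-1$ and $3$. So the reduction has Arf invariant zero exactly when the determinant is $\pm1$ modulo $8$. It follows that
$$\operatorname{Arf}\Theta\equiv\operatorname{Arf}\varphi+(\dim M)/|C|\pmod 2.$$

Let $n$ be the degree of the minimal polynomial of $\tau$. It is the order of $2$ modulo the order of $\tau$ in $\Delta$. Lemma 2.2 gives $\operatorname{Arf}\varphi\equiv(\dim M)/n$. Since $f$ is odd, Lemma 2.1 shows that $|C|$ is the $2$-part of $n$. The two terms therefore cancel. ∎

### Obstruction classes

Let $1\to\mathbb F_2\to H\to V\to1$ be a central extension of finite groups with $T$-action, where $V$ is an $\mathbb F_2[T]$-module. Squaring in $H$ defines a quadratic form $\varphi$ on $V$. Its polarization $b$ is the commutator pairing. We call $H$ a *Heisenberg group over $V$* if $b$ is nondegenerate.

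Given $G\to T$ and $\alpha\in Z^1(G,V)$, choose a lift $\tilde\alpha:G\to H$. Let $\delta_H(\alpha)\in H^2(G,\mathbb F_2)$ be the class of
$$(g,g')\longmapsto\tilde\alpha(g)\cdot{}^g\tilde\alpha(g')\cdot\tilde\alpha(gg')^{-1}.$$
This is the pullback of the extension $H\rtimes T$ along the homomorphism $G\to V\rtimes T$ defined by $\alpha$. It depends only on the class of $\alpha$. Lifting $\alpha+\alpha'$ by $\tilde\alpha\tilde\alpha'$ gives
$$\delta_H(\alpha+\alpha')=\delta_H(\alpha)+\delta_H(\alpha')+\alpha'\cup_b\alpha. \tag{2}$$

## 3. A recognition theorem

Fix a profinite group $\Gamma$, a surjection $\Gamma\to T$ with pro-$2$ kernel, and a character $\chi:\Gamma\to\mathbb Z_2^\times$. Let $D$ be $\mathbb Q_2/\mathbb Z_2$ with the action given by $\chi$. Identify $\mathbb F_2$ with $D[2]$.

**Definition.** A *model of degree $d$ over $\Gamma$* consists of a finitely generated profinite group $G$, a surjection $\pi:G\to\Gamma$ with pro-$2$ kernel, and a homomorphism
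$$\operatorname{inv}:H^2(G,D)\to\mathbb Q_2/\mathbb Z_2,$$
satisfying the three conditions below. We also write $\operatorname{inv}$ for the induced map $H^2(G,\mathbb F_2)\to\mathbb F_2$.

- **(M1)** The map $\operatorname{inv}$ is injective on $H^2(G,\mathbb F_2)$, and $H^2(G,M)=0$ for every nontrivial simple $M$.
- **(M2)** For every simple $M$, the pairing $\operatorname{inv}(\alpha\cup\beta)$ between $H^1(G,M)$ and $H^1(G,M^*)$ is perfect. The dimension of $H^1(G,M)$ is $d+2$ if $M$ is trivial, and $d\dim M$ otherwise.
- **(M3)** For every Heisenberg group $H$ over a ramified simple module $M$, the quadratic form $Q_H=\operatorname{inv}\circ\,\delta_H$ on $H^1(G,M)$ has Arf invariant zero.

The form in (M3) is nondegenerate by (2) and (M2). The *fundamental class* of the model is the map
$$\operatorname{inv}\circ\,\pi^*:H^2(\Gamma,D)\to\mathbb Q_2/\mathbb Z_2.$$

**Theorem 3.1.** *Two models over $\Gamma$ with the same degree and the same fundamental class are isomorphic as profinite groups over $\Gamma$.*

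*Proof.* We first record two consequences of the axioms. By (M2), every simple $M$ satisfies
$$|Z^1(G,M)|=|M|^{d+1}\,|(M^*)^T|. \tag{3}$$

Next, let $H$ be a Heisenberg group over a simple module $M$. Then $\dim M\geq 2$, so $M$ is nontrivial. We claim that
$$\mathfrak g(H)=\sum_{\alpha\in Z^1(G,M)}(-1)^{Q_H(\alpha)}=(-1)^{\operatorname{Arf}Q_H}|M|^{1+d/2} \tag{4}$$
is the same for all models of degree $d$.

For ramified $M$ this is (M3). For unramified $M$, the element $\tau$ acts trivially on $H$, because the automorphisms of $H$ that are trivial on $M$ form a $2$-group. So the action of $\sigma$ on $H$ commutes with that of $G$. It induces an isometry of $Q_H$ with irreducible minimal polynomial of degree $\dim M$. Lemma 2.2 gives $\operatorname{Arf}Q_H\equiv d$, which proves the claim.

**Weighted counts.** Let $E\to\Gamma$ be a homomorphism of profinite groups whose kernel $N$ is a finite $2$-group. Let $\kappa\in H^2(E,D)$. Write $\mathbf e(x)=\exp(2\pi ix)$, and put
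$$Z_G(E,\kappa)=\sum_{\rho}\mathbf e(\operatorname{inv}\rho^*\kappa),$$
where $\rho$ runs over the finitely many homomorphisms $G\to E$ over $\Gamma$.

We show by induction on $|N|$ that the two models have the same $Z_G(E,\kappa)$. If $E\to\Gamma$ is not surjective, both sums are empty. If it is bijective, the assertion is the equality of the fundamental classes.

Otherwise choose a minimal nontrivial normal subgroup $M$ of $E$ inside $N$. It is a simple module. Represent $\kappa$ by an extension
$$1\to D\to\tilde E\to E\to1,$$
with $D$ discrete, and let $\tilde M$ be the preimage of $M$. The group $D$ is central in $\tilde M$. Commutators in $\tilde M$ define an invariant alternating form $b:M\times M\to D[2]$. Since $M$ is simple, $b$ is zero or nondegenerate.

**Case 1: $b=0$.** Put $\bar E=E/M$. Then
$$0\to D\to\tilde M\to M\to0$$
is an exact sequence of $\bar E$-modules. Since $D$ is divisible, the set $\Sigma$ of additive sections $M\to\tilde M$ is a torsor under $\operatorname{Hom}(M,D)=M^*$.

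The group $\bar E$ acts on $\Sigma$. For $s\in\Sigma$, let $\bar E_s$ be its stabilizer, and let $p_s:\tilde M\to D$ be the retraction with kernel $s(M)$. Let $\theta\in H^2(\bar E,\tilde M)$ be the class of $\tilde E$, and put
$$\kappa_s=p_{s*}(\theta|_{\bar E_s})\in H^2(\bar E_s,D).$$
It suffices to prove
$$Z_G(E,\kappa)=|M|^{d+1}\sum_{s\in\Sigma}Z_G(\bar E_s,\kappa_s).$$
This follows by summing, over all $\bar\rho:G\to\bar E$ over $\Gamma$, the identity
$$\sum_{\rho\text{ lifting }\bar\rho}\mathbf e(\operatorname{inv}\rho^*\kappa)
=|M|^{d+1}\sum_{s\in\Sigma^G}\mathbf e(\operatorname{inv}p_{s*}\bar\rho^*\theta). \tag{5}$$
Here $G$ acts on $\Sigma$ and $\tilde M$ through $\bar\rho$.

To prove (5), let $o\in H^2(G,M)$ be the image of $\bar\rho^*\theta$. It is the obstruction to lifting $\bar\rho$ to $E$. Let $\eta\in H^1(G,M^*)$ be the class of the torsor $\Sigma$.

If a lift $\rho$ exists, then $\rho^*\kappa$ maps to $\bar\rho^*\theta$ in $H^2(G,\tilde M)$. The lifts are then the maps $\alpha\rho$ with $\alpha\in Z^1(G,M)$. Comparing factor sets gives
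$$(\alpha\rho)^*\kappa-\rho^*\kappa=\partial\alpha=\eta\cup\alpha,$$
where $\partial:H^1(G,M)\to H^2(G,D)$ is the connecting map. There are three possibilities.

- Suppose $\eta\ne0$. Then $\Sigma^G$ is empty. The left side of (5) is either empty or, by (M2), a multiple of the sum of a nontrivial character of $Z^1(G,M)$. Both sides vanish.
- Suppose $\eta=0$ and $o=0$. Then $\rho^*\kappa=p_{s*}\bar\rho^*\theta$ for every lift $\rho$ and every $s\in\Sigma^G$. So (5) reduces to (3).
- Suppose $\eta=0$ and $o\ne0$. The left side is empty. By (M1), $M=\mathbb F_2$ and $\operatorname{inv}o\ne0$. There are two sections, and their retractions differ by the map $\tilde M\to M=\mathbb F_2\subset D$. The two terms on the right therefore cancel.

**Case 2: $b$ is nondegenerate.** The quadratic forms on $M$ with polarization $b$ form a torsor under $M^*$. By (1), there is a $T$-invariant one, say $\varphi$. Put
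$$H=\{x\in\tilde M: x^2=\varphi(\bar x)\},$$
where $\bar x$ is the image of $x$ in $M$.

This is a subgroup because $\varphi$ has polarization $b$. It surjects onto $M$ because $D$ is divisible. It meets $D$ in $\mathbb F_2$, and it is normal in $\tilde E$. Since $D$ centralizes $H$, the group $E$ acts on $H$.

The automorphisms of $H$ that are trivial on $M$ form the group $M^*$. As $b$ is nondegenerate, they are exactly the inner automorphisms, and we identify this group with $M$. Therefore
$$\{(\gamma,g)\in\operatorname{Aut}(H)\times T:\ \gamma\text{ and }g\text{ agree on }M\}$$
is an extension of $T$ by $M$. It surjects onto $T$ because $E$ maps to it. By (1) it splits. A splitting gives a $T$-action on $H$, which makes $H$ a Heisenberg group over $M$.

Let $E'\subset E$ consist of the elements that act on $H$ as their images in $T$ do. Then $E=M\rtimes E'$. So every $\rho:G\to E$ over $\Gamma$ is uniquely of the form $\alpha\rho'$, with $\rho':G\to E'$ over $\Gamma$ and $\alpha\in Z^1(G,M)$.

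Lift $\alpha$ to $H$ and $\rho'$ to $\tilde E$, and multiply the lifts. The resulting factor set gives
$$\rho^*\kappa=\delta_H(\alpha)+\rho'^*\kappa\quad\text{in }H^2(G,D).$$
Hence
$$Z_G(E,\kappa)=\mathfrak g(H)\,Z_G(E',\kappa|_{E'}).$$
None of the choices involved $G$. By (4), the induction is complete.

**Conclusion.** Call the two models $G$ and $G'$. Taking $\kappa=0$ shows that they have equally many homomorphisms over $\Gamma$ to each $E$. Sorting homomorphisms by their images, and inducting on $|N|$, shows that they have equally many surjections over $\Gamma$ onto each $E$.

Apply this to $E=G/(W\cap\ker\pi)$, for $W$ open and normal in $G$. The sets of surjections $G'\to E$ over $\Gamma$ are finite and nonempty. A point of their inverse limit is a surjection $G'\to G$ over $\Gamma$. By symmetry there is also a surjection $G\to G'$. Finitely generated profinite groups are Hopfian, so both maps are isomorphisms. ∎

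## 4. The Galois group is a model

We write Hilbert symbols additively, as classes in $H^2(-,\mathbb F_2)$. We write $w_1,w_2$ for the Stiefel–Whitney classes of a real representation with finite image. Recall that in a dyadic field every element of $1+4\mathfrak m$ is a square.

**Lemma 4.1.** *Let $L/L_0$ be an unramified quadratic extension of dyadic fields, and let $u\in1+2\mathfrak m_L$. Let $\varrho$ be the real representation of $G_{L_0}$ induced from the quadratic Kummer character of $u$. Then $w_2(\varrho)=0$.*

*Proof.* We use Serre's formula [Se, Théorème 1]. If the trace form of an étale algebra is $\langle a_1,\dots,a_j\rangle$, and $\Pi$ is its permutation representation, then
$$\sum_{i<i'}(a_i,a_{i'})=w_2(\Pi)+(2,a_1\cdots a_j).$$

Write $L=L_0(\sqrt\delta)$, $s=\operatorname{Tr}_{L/L_0}u$ and $n=N_{L/L_0}u$. Note that $s/2$ is a unit. The quartic $L_0$-algebra $L[X]/(X^2-u)$ has trace form $\langle1,\delta,2s,2s\delta n\rangle$. Its permutation representation is the sum of $1$, the character of $\delta$, and $\varrho$. Also $w_1(\varrho)=(\delta n)$. Serre's formula becomes
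$$(\delta,\delta n)+(2s,-\delta n)=w_2(\varrho)+(\delta,\delta n)+(2,n).$$
Since $(2,-1)=0$, we obtain
$$w_2(\varrho)=(2s,\delta)+(s,-n).$$

The first symbol vanishes because $2s$ has even valuation and $L/L_0$ is unramified. The second vanishes because $s-n=1-N_{L/L_0}(u-1)$ is a nonzero square. ∎

**Proposition 4.2.** *Let $\Gamma$ be as in Theorem C, and identify $D$ with $\mu_{2^\infty}$. With the invariant map of class field theory, $G_K$ is a model of degree $d$ over $\Gamma$.*

*Proof.* Conditions (M1) and (M2) follow from Tate duality and the Euler characteristic formula. For (M3), let $H$ be a Heisenberg group over a ramified simple module $M$. We construct a half-dimensional subspace $W\subset H^1(G_K,M)$ on which $Q_H$ vanishes.

Take $\Delta$ and $C$ as in Lemma 2.1, and let $L/K$ be the tame extension with group $\Delta$. The kernel of $T\to\Delta$ acts on $H$ through a $T$-equivariant homomorphism to $M^*$. This homomorphism factors through $\nu$, so its image lies in $(M^*)^T=0$. Thus $\Delta$ acts on $H$.

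**Step 1: the subspace.** Since $M$ is projective, the functor $\mathcal F(X)=(X\otimes M)^\Delta$ is exact, and
$$H^1(G_K,M)=\mathcal F(L^\times/L^{\times2}).$$
Let $Y\subset Y'$ be the images of $1+2\mathfrak m_L$ and $1+2\mathcal O_L$ in $L^\times/L^{\times2}$. Put $W=\mathcal F(Y)$.

We check that $Y'=Y^\perp$ for the Hilbert symbol. Let $0\ne x\in2\mathfrak m_L$ and $x'\in2\mathcal O_L$. Then
$$(1-x)+x(1-x')=1-xx'$$
is a square. Hence $(1-x,x(1-x'))=0$, and so $(1-x,1-x')=0$.

The unit filtration of $L^\times/L^{\times2}$ has a graded piece of dimension $f_L$ at each odd level between $0$ and $2e_L$. It has a piece of dimension one at level $2e_L$, and no other pieces at positive levels. Consequently
$$\dim Y+\dim Y'=e_Lf_L+2=\dim L^\times/L^{\times2}.$$
This proves $Y'=Y^\perp$.

Inertia acts trivially on $2\mathcal O_L/2\mathfrak m_L$, and hence on $Y'/Y$. Since $M^\tau=0$, we get $\mathcal F(Y'/Y)=0$. The quotient of $L^\times/L^{\times2}$ by $Y'$ is $Y^*$. Because $M\cong M^*$ and $Y\otimes M$ is projective,
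$$\dim\mathcal F(Y^*)=\dim(Y\otimes M)_\Delta=\dim\mathcal F(Y).$$
Therefore $\dim H^1(G_K,M)=2\dim W$.

**Step 2: vanishing.** Let $\alpha$ represent a class in $W$, and put $K'=L^C$. The degree $[K':K]$ is odd, so it suffices to show that $\delta_H(\alpha)$ vanishes over $K'$. The extension $L/K'$ is unramified.

The cocycle $\alpha$ defines $\rho:G_{K'}\to M\rtimes C$. The restriction of $\delta_H(\alpha)$ is the pullback of the class of $H\rtimes C$. We show that $\rho^*$ kills all of $H^2(M\rtimes C,\mathbb F_2)$.

Since $H^1(C,M^*)=0$, a class that vanishes on $M$ is inflated from $C$. Its pullback vanishes, because $G_{K'}\to C$ factors through $\widehat{\mathbb Z}$.

Choose coordinates $X_i$ on $M$ that are permuted freely by $C$. By the definition of $W$, each $X_i\circ\alpha|_{G_L}$ is the Kummer character of some $a_i\in1+2\mathfrak m_L$. The space $H^2(M,\mathbb F_2)^C$ is spanned by the orbit sums of the monomials $X_iX_j$. It remains to extend each orbit sum to a class on $M\rtimes C$ that is killed by $\rho^*$.

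We do this by corestriction from subgroups containing $M$. These corestrictions commute with $\rho^*$, because $G_{K'}\to C$ is surjective.

- If $X_iX_j$ has trivial stabilizer, take its corestriction from $M$. The pullback is $\operatorname{cor}_{L/K'}(a_i,a_j)$, which is zero by Step 1.
- Otherwise the stabilizer is generated by the involution $\iota\in C$, which interchanges $X_i$ and $X_j$. These two coordinates give a representation
$$M\rtimes\langle\iota\rangle\longrightarrow\{\pm1\}^2\rtimes\langle\iota\rangle\subset O_2(\mathbb R).$$
Its class $w_2$ restricts to $X_iX_j$ on $M$. Take the corestriction of $w_2$. The pullback of the representation is induced from the Kummer character of $a_i$. So the pullback of $w_2$ vanishes by Lemma 4.1, with $L_0=L^{\iota}$.

Thus $Q_H$ vanishes on $W$, and (M3) holds. ∎

## 5. The presented group is a model

Put $\Gamma_0=T\times U$. Define $\chi$ on $\Gamma_0$ by $\chi(g,u)=c^{\nu(g)}u$. There is a homomorphism
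$$G_K\to\Gamma_0,\qquad g\mapsto\bigl(\bar g,\ \chi(g)c^{-\nu(\bar g)}\bigr),$$
where $\bar g$ is the image of $g$ in $T$. It is surjective, since $\chi$ maps wild inertia onto $U$. It identifies $\Gamma_0$ with $\operatorname{Gal}(K^{\rm tame}(\mu_{2^\infty})/K)$.

Let $F$ be the group defined by the first two conditions of Theorem A. Explicitly, take the free profinite product of $T$ with the free profinite group on the $x_i$. Then replace the closed normal subgroup generated by the $x_i$ by its maximal pro-$2$ quotient. Put $r=AB\in F$, and let $\mathcal G$ be the quotient of $F$ by the closed normal subgroup generated by $r$.

Define $F\to\Gamma_0$ to be the identity on $T$ and to send $x_i$ to $(1,\chi(x_i))$. Here $\chi(x_i)=1$, with these exceptions:

| Case | Values |
|---|---|
| I | $\chi(x_1)=a$ |
| II | $\chi(x_1)=a,\quad \chi(x_3)=-1$ |
| III | $\chi(x_0)=a,\quad \chi(x_1)=-1,\quad \chi(x_2)=c^h$ |
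| IV | $\chi(x_0)=a,\quad \chi(x_1)=-c^h$ |

These values lie in $U$ and generate it, since $c^h=a^{(c-1)/2}$ in the last two cases. They are chosen so that

$(*)$ every factor $\{g,x\}_n$ of $A$, including each commutator, has $\chi(g)=n$ and $\chi(x)=1$; and in case IV, $\chi(z)=-1$.

Also $\chi(v_i)=1$, so $\chi(r)=1$.

In $T$, all the $u_i$ and $v_i$ become trivial. So $r$ maps to $1$ in cases I and II, and to $S^{t(c-1)-2h}=1$ in cases III and IV. We obtain a surjection $\mathcal G\to\Gamma_0$ with pro-$2$ kernel.

**Proposition 5.1.** *With the invariant map constructed below, $\mathcal G$ is a model of degree $d$ over $\Gamma_0$.*

The proof occupies the rest of this section.

### 5.1. The invariant map

Let $X$ be a finite $2$-primary $\mathcal G$-module, and let $\tilde{\mathcal G}$ be an extension of $\mathcal G$ by $X$. The map $F\to\mathcal G$ lifts to $\tilde{\mathcal G}$. Indeed, it lifts on $T$ because $\operatorname{cd}_2T=1$, and arbitrary lifts of the $x_i$ lie in a normal pro-$2$ subgroup.

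The lift sends $r$ to an element of $X$. Changing the lift by $\alpha\in Z^1(F,X)$ changes this element by $\alpha(r)$. The extension splits exactly when some lift kills $r$. The construction respects Baer sums and pushouts, so it gives a natural injective homomorphism
$$H^2(\mathcal G,X)\hookrightarrow X/\{\alpha(r):\alpha\in Z^1(F,X)\}. \tag{6}$$

For $X=D[2^j]$, every $\alpha(r)$ is zero. To see this, consider
$$(\alpha,\chi):F\to D[2^j]\rtimes\mathbb Z_2^\times.$$
The target is pro-$2$. So in the target $\tau=1$, $u_i=x_i$ and $v_i=1$, whence $B=1$. Each factor $\{g,x\}_n$ of $A$ is trivial by $(*)$. In case IV, $z^2$ is trivial because $\chi(z)=-1$.

Passing to the limit in (6) defines
$$\operatorname{inv}:H^2(\mathcal G,D)\to D=\mathbb Q_2/\mathbb Z_2.$$
It is injective on $H^2(\mathcal G,\mathbb F_2)$.

By construction, $Q_H(\alpha)=\operatorname{inv}\delta_H(\alpha)$ can be computed as follows. Lift the homomorphism $F\to V\rtimes T$ defined by $\alpha$ to $H\rtimes T$, and evaluate it at $r$.

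For a simple module $M$, let $H(M)=\mathbb F_2\times M\times M^*$, with multiplication
$$(j,x,\lambda)(j',x',\lambda')=(j+j'+\lambda'(x),\ x+x',\ \lambda+\lambda').$$
This is a Heisenberg group over $M\oplus M^*$, and
$$Q_{H(M)}(\alpha,\beta)=\operatorname{inv}(\alpha\cup\beta).$$
So the pairing in (M2) is perfect exactly when $Q_{H(M)}$ is nondegenerate.

### 5.2. The trivial module

By §5.1, $H^1(\mathcal G,\mathbb F_2)=\operatorname{Hom}(F,\mathbb F_2)$. This space has dimension $d+2$.

To compute $\operatorname{inv}(\alpha\cup\beta)$, evaluate $r$ in the $2$-group $H(\mathbb F_2)$. Again $B=1$. A factor $\{g,x\}_n=[g,x]x^{1-n}$ of $A$ contributes
$$\alpha(g)\beta(x)+\alpha(x)\beta(g)+\tfrac{n-1}{2}\,\alpha(x)\beta(x). \tag{7}$$
The factor $z^2$ contributes $\alpha(z)\beta(z)$.

The $d+2$ entries of these factors form a basis of the maximal elementary abelian $2$-quotient of $F$. In the dual basis, the pairing is block diagonal, with blocks $\begin{pmatrix}0&1\\1&*\end{pmatrix}$ and possibly one block $(1)$. Hence it is perfect.

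### 5.3. Nontrivial modules

Let $M$ be nontrivial and simple. We treat two situations together:

- $V=M\oplus M^*$ and $H=H(M)$;
- $V=M$ is ramified and $H$ is any Heisenberg group over $M$.

By (1), each class in $H^1(F,V)$ has a unique representative $\alpha$ that vanishes on $T$. The values $\xi_i=\alpha(x_i)$ are arbitrary. The subspace $H^1(\mathcal G,V)$ is defined by $\alpha(r)=0$.

Lift $\alpha$ to a homomorphism $F\to H\rtimes T$ that is the identity on $T$. If $\xi_0=0$, send $x_0$ to $1$. We evaluate all words in $H\rtimes T$.

**Unramified $M$.** Both $\tau$ and $S$ centralize $H$. So $u_i=x_i$ and $B=1$. The powers of $S$ in $A$ commute with all the other letters of $A$, and they cancel. Since $c$ and $a$ are odd,
$$\alpha(r)=(\sigma-1)\xi_0.$$
The operator $\sigma-1$ is invertible on $V$. Thus $H^1(\mathcal G,V)=V^d$, with coordinates $\xi_1,\dots,\xi_d$.

On this space $Q_H$ is an orthogonal sum of forms
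$$b(\xi_i,\xi_{i+1})+\tfrac{n-1}{2}\,\varphi(\xi_{i+1}),$$
together with $\varphi(\xi_1)$ in case IV. Each summand is nondegenerate.

**Ramified $M$.** The element $u_i$ lies in $H$ and commutes with $x_i\tau$. Its image in $V$ is therefore fixed by $\tau$, and so is zero. Thus $u_i$ lies in the central subgroup $\mathbb F_2$.

Each $u_i$ has even exponent sum in $A$, and $A$ maps to $1$ in $T$. Hence $A=1$. The element $v_i$ is a lift of $\xi_i$, so
$$\alpha(r)=\xi_0.$$
Again $H^1(\mathcal G,V)=V^d$. When $\xi_0=0$ we have $v_0=1$, and evaluating $B$ gives
$$
Q_H=\begin{cases}
b(\xi_1,\xi_2)+\dots+b(\xi_{d-1},\xi_d)&(d\text{ even}),\\
\varphi(\xi_1)+b(\xi_1,S\xi_1)+b(\xi_2,\xi_3)+\dots+b(\xi_{d-1},\xi_d)&(d\text{ odd}).
\end{cases}
$$

Each summand $b(\xi_i,\xi_{i+1})$ is hyperbolic. The form $\varphi(\xi)+b(\xi,S\xi)$ has polarization $b(\xi,(1+S+S^{-1})\xi')$. This is nondegenerate because $S$ is unipotent. So $Q_H$ is nondegenerate.

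If $V=M$, then $Q_H$ has Arf invariant zero. For even $d$ this is clear. For odd $d$, the residue degree $f$ is odd and Lemma 2.3 applies. This proves (M3).

In both the ramified and unramified cases, $\alpha\mapsto\alpha(r)$ is surjective. So (6) gives $H^2(\mathcal G,M)=0$. The same formulas give $\dim H^1(\mathcal G,M)=d\dim M$. This completes the proof of (M1), (M2) and Proposition 5.1. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** By Theorem 3.1 and Propositions 4.2 and 5.1, it suffices to compare the two fundamental classes. Since $\ker\nu$ has order prime to $2$ and acts trivially on $D$,
$$H^2(\Gamma_0,D)=H^2(\mathbb Z_2\times U,D).$$

In case I, $\mathbb Z_2\times U\cong\mathbb Z_2^2$. Its second cohomology is isomorphic to the group of coinvariants of $D$. This vanishes because $(a-1)D=D$, so there is nothing to check.

In the other cases, $\mathbb Z_2\times U=\mathbb Z_2\times\langle a\rangle\times\{\pm1\}$. Let $\bar\nu,\psi,\varepsilon$ be the $\mathbb F_2$-valued characters dual to the three generators. The element $-1$ acts on $D$ by negation. Hence
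$$H^0(\{\pm1\},D)=\mathbb F_2,\qquad H^1(\{\pm1\},D)=0,\qquad H^2(\{\pm1\},D)\cong\mathbb F_2,$$
and the last group is generated by the image of $\varepsilon\cup\varepsilon$. We get an exact sequence
$$H^2(\mathbb Z_2\times\langle a\rangle,\mathbb F_2)\to H^2(\Gamma_0,D)\to H^2(\{\pm1\},D).$$
So $H^2(\Gamma_0,D)$ is generated by the images of $\bar\nu\cup\psi$ and $\varepsilon\cup\varepsilon$. We show that both models satisfy
$$\operatorname{inv}(\bar\nu\cup\psi)=m\bmod2,\qquad \operatorname{inv}(\varepsilon\cup\varepsilon)=d\bmod2. \tag{8}$$

*The group $G_K$.* Since $c\equiv1\pmod4$, the character $\varepsilon$ is the Kummer character of $-1$. The symbol $(-1,-1)$ is nonzero over $\mathbb Q_2$, and restriction to $K$ multiplies its invariant by $d$. This gives the second equality.

The character $\bar\nu$ is the unramified quadratic character. If $\psi$ is the Kummer character of $w\in K^\times$, then $\operatorname{inv}(\bar\nu\cup\psi)=v_K(w)\bmod2$.

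On $U$, the kernel of $\psi$ is $\pm(1+2^{k+1}\mathbb Z_2)$. So over the maximal unramified extension $K^{\rm ur}$,
$$K^{\rm ur}(\sqrt w)=K^{\rm ur}(\zeta+\zeta^{-1}),$$
where $\zeta$ is a primitive $2^{k+1}$-th root of unity. The element $(\zeta+\zeta^{-1})^2$ is a uniformizer of $\mathbb Q_2(\zeta^2+\zeta^{-2})$. This field is totally ramified of degree $2^{k-2}=[\mathbb Z_2^\times:U]$. Therefore
$$v_K(w)\equiv e/2^{k-2}=m\pmod2.$$

*The group $\mathcal G$.* We use (7). We have $\bar\nu(\sigma)=1$ and $\bar\nu(y)=t\bmod 2$. The character $\bar\nu$ vanishes on the other entries of $A$; for $z$ this holds because $h$ is even. Since $c\equiv1\pmod4$,
$$\operatorname{inv}(\bar\nu\cup\psi)=\psi(y)+t\,\psi(\sigma)=\psi(x_0).$$
This is $0$ in case II and $1$ in cases III and IV, as required.

The character $\varepsilon$ is $\chi$ modulo $4$. By $(*)$ and (7), no factor $\{g,x\}_n$ contributes to $\operatorname{inv}(\varepsilon\cup\varepsilon)$. The factor $z^2$ contributes $1$, and it occurs exactly when $d$ is odd.

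This proves (8). Hence $\mathcal G\cong G_K$ over $\Gamma_0$. In particular, the kernels of the two maps to $T$ correspond. ∎

**Proof of Theorem B.** The field $K^0$ determines the image of $G_K$ in $\operatorname{Gal}(\mathbb Q_2^{\rm ab}/\mathbb Q_2)$. It therefore determines $f$, $U$ and $cU$. Together with $d$, these data allow the same choice of parameters in Theorem A for $K$ and for $L$. This proves sufficiency.

Necessity is classical, and we recall the argument. The degree is $\dim H^1(G_K,\mathbb F_2)-2$. By Tate duality, $\mu_n$ is the only $G_K$-module $X$, up to isomorphism, that is cyclic of order $n$ and has $|H^2(G_K,X)|=n$. So any isomorphism $G_K\cong G_L$ preserves the full cyclotomic character. By the local Kronecker–Weber theorem, the image of this character is $\operatorname{Gal}(\mathbb Q_2^{\rm ab}/K^0)\subset\widehat{\mathbb Z}^\times$. Hence $K^0=L^0$. ∎

## 7. Automorphisms

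**Proof of Theorem C.** An automorphism of $G_K$ preserves $\chi$, as just recalled. It acts on $H^2(G_K,D)\cong\mathbb Q_2/\mathbb Z_2$ by a unit. So the conditions are necessary.

Conversely, let $\gamma\in\operatorname{Aut}(\Gamma)$ satisfy them, and let $\pi:G_K\to\Gamma$ be the projection.

The subgroup $\langle\tau\rangle\subset T$ is torsion-free, and $T/\langle\tau\rangle$ acts faithfully on it. It is therefore the centralizer of $[T,T]=\langle\tau^{q-1}\rangle$, and so is characteristic. A normal pro-$2$ subgroup of $T$ centralizes $\langle\tau\rangle$, and hence is trivial. Thus $\ker(\Gamma\to T)$ is the largest normal pro-$2$ subgroup of $\Gamma$. It follows that $\gamma$ induces an automorphism of $T$ that preserves $\langle\tau\rangle$.

By Proposition 4.2, $(G_K,\gamma\pi,\lambda\operatorname{inv})$ is then a model for every $\lambda\in\mathbb Z_2^\times$. For a suitable $\lambda$, it has the same fundamental class as $(G_K,\pi,\operatorname{inv})$. Theorem 3.1 provides the lift. ∎

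For Theorem D we follow Nishio's argument, with Theorem C in place of Wingberg's theorem. We use the following case of [Ni, Theorem 1.2]. Let $J$ be a finite group and $P_1$ a normal $2$-subgroup, with Frattini subgroup $\Phi(P_1)$. Then the automorphisms of $J$ that preserve $P_1$ and are trivial on $J/\Phi(P_1)$ form a $2$-group.

**Proof of Theorem D.** Choose $n\ge3$ prime to $f$. Let $M=\mathbb F_{2^n}$. Let $\tau$ act by multiplication by a generator $\zeta$ of $\mathbb F_{2^n}^\times$, and let $\sigma$ act by $x\mapsto x^q$. Then $M$ is simple and $\operatorname{End}_T(M)=\mathbb F_2$. Also $M\not\cong M^*$, because $\zeta^{-1}$ is not conjugate to $\zeta$ over $\mathbb F_2$.

Put $\ell=dn$. Choose cocycles $\alpha_1,\dots,\alpha_\ell$ and $\beta_1,\dots,\beta_\ell$ that represent dual bases of $H^1(G_K,M)$ and $H^1(G_K,M^*)$.

Let $P$ be wild inertia. Let $R$ be the intersection of $P\cap\ker\chi$ with the kernels of all $G_K$-equivariant homomorphisms from $P$ to simple modules other than $M$ and $M^*$. Put
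$$\Gamma_1=G_K/R,\qquad V=M^\ell\oplus(M^*)^\ell,\qquad\Gamma=V\rtimes\Gamma_1.$$

The cocycles define a homomorphism $G_K\to\Gamma$. By (1), their restrictions to $P$ are bases of $\operatorname{Hom}_{G_K}(P,M)$ and $\operatorname{Hom}_{G_K}(P,M^*)$. So $P$ surjects onto $V$. The abelian group $P/R$ has no composition factor $M$ or $M^*$. Hence $G_K\to\Gamma$ is surjective, and $H^1(\Gamma_1,V^*)=0$.

The group $H^2(V,D)$ is the space of alternating $\mathbb F_2$-valued forms on $V$. Its invariants are spanned by the pairings between one copy of $M$ and one copy of $M^*$. By the Hochschild–Serre spectral sequence, $H^2(\Gamma,D)$ is therefore generated by classes inflated from $\Gamma_1$ and by the classes $\alpha_i\cup\beta_j$.

Let $GL_\ell(\mathbb F_2)$ act on $M^\ell$ in the standard way, on $(M^*)^\ell$ contragrediently, and on $\Gamma_1$ trivially. Since $\operatorname{inv}(\alpha_i\cup\beta_j)=\delta_{ij}$, this action preserves the fundamental class. It also preserves $\chi$. Theorem C gives an exact sequence
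$$1\to\mathcal K\to\mathcal A\to GL_\ell(\mathbb F_2)\to1,$$
where $\mathcal A$ is a closed subgroup of $\operatorname{Aut}(G_K)$ and $\mathcal K$ consists of the automorphisms that are trivial on $\Gamma$.

We claim that $\mathcal K$ is pro-$2$. Let $\gamma\in\mathcal K$. Let $J$ be the quotient of $G_K$ by an open characteristic subgroup, let $P_1$ be the image of $P$, and put $X=P_1/\Phi(P_1)$.

Since $\gamma$ is trivial on $J/P_1$, it acts $T$-linearly on $X$. It is trivial on $X/\operatorname{rad}X$, because every equivariant homomorphism from $P$ to a simple module factors through the image of $P$ in $\Gamma$. So $\gamma$ is unipotent on $X$, and some $\gamma^{2^j}$ is trivial on both $X$ and $J/P_1$. On $J/\Phi(P_1)$ this power is given by a cocycle with values in $X$, so its square is trivial there. By Nishio's theorem, $\gamma$ has $2$-power order on $J$. This proves the claim.

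By the profinite Schur–Zassenhaus theorem [RZ, Theorem 2.3.15], every subgroup of odd order of $GL_\ell(\mathbb F_2)$ lifts isomorphically to $\mathcal A$. Since $\ell$ can be arbitrarily large, every finite group of odd order occurs. Finally, $G_K$ is centre-free and torsion-free, so a finite subgroup of $\operatorname{Aut}(G_K)$ contains no nontrivial inner automorphism. ∎
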